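\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{scholium}[theorem]{Scholium}

\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\A}{\mathcal A}
\newcommand{\MM}{\mathcal M}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\PSL}{\mathrm{PSL}}

\begin{document}

\title{Finitely generated maximal subgroups from fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20E28, 22E40 (Primary), 20F65, 20F67 (Secondary)}
\keywords{maximal subgroup, complex hyperbolic lattice, fiber product, subgroup separability}

\begin{abstract}
Let $1\to K\to G\to Q\to 1$ be an exact sequence of finitely generated groups with $Q$ large. Under a transversality condition on $K$, we show that a finite index subgroup of $G$ has finitely generated maximal subgroups of infinite index. We deduce that there are cocompact lattices in $\PU(2,1)$, both arithmetic and non-arithmetic, that have such subgroups. This answers, for $\PU(2,1)$, a question going back to Margulis and Soifer. We obtain similar results for all large cocompact arithmetic lattices in $\PU(n,1)$, $n\ge2$, and for cubulated hyperbolic extensions.
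\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is the free group on $x,y$. A group is \emph{large} if a subgroup of finite index maps onto $F$. This paper is organized around the following Scholium.

\begin{scholium}\label{schol}
Suppose that in an exact sequence
$$1\to K\to G\to Q\to 1\qquad(*)$$
of finitely generated groups, the base $Q$ and the fiber $K$ account for two independent large quotients of $G$. Then the fiber products in $F\times F$ virtually pull back to finitely generated subgroups of $G$.
\end{scholium}

We have two families of examples in mind.
\begin{enumerate}
\item $G$ is a cocompact lattice in $\PU(n,1)$, and $(*)$ comes from a holomorphic map of the ball quotient onto a hyperbolic curve. Here $K$ is the image of the fundamental group of a regular fiber.
\item $G$ is a cubulated hyperbolic group, $K$ is a closed surface group or a free group, and $Q$ is a non-abelian free group.
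\end{enumerate}

Our main application is to maximal subgroups. Margulis and Soifer \cite{MS} proved that a finitely generated linear group has a maximal subgroup of infinite index unless it is virtually solvable. For extensions and refinements see \cite{GG,GM}. These subgroups are produced by Zorn's lemma, which gives no control on the number of generators. The question whether a maximal subgroup of infinite index in a lattice can be \emph{finitely generated} goes back to Margulis and Soifer; see the survey \cite{GGS}, and \cite{AM} for the analogous question on one-relator groups. The answer is negative for lattices in $\PSL_2(\mathbb R)$, since these are subgroup separable \cite{Scott}. Glasner, Souto and Storm \cite{GSS} proved that it is negative for lattices in $\PSL_2(\mathbb C)$. Among non-compact simple Lie groups of rank one, the next in order of dimension is $\PU(2,1)$. We show that here the answer is positive.

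The simplest example is the following. Let $\Gamma$ be the pure mapping class group of the sphere with five marked points, modulo the fifth powers of all Dehn twists. This is a cocompact lattice in $\PU(2,1)$. Forgetting a marked point maps $\Gamma$ onto the $(5,5,5)$ triangle group, with finitely generated kernel. Two such maps, for different marked points, give two homomorphisms from a finite index subgroup of $\Gamma$ onto Thompson's simple group $V$. For suitable choices, the subgroup on which they agree is finitely generated, maximal, and of infinite index. More generally we have (see Theorems \ref{thm-dm} and \ref{thm-arith}):

\begin{theorem}\label{thm-intro}
There are torsion-free cocompact lattices in $\PU(2,1)$, both arithmetic and non-arithmetic, that contain infinitely many conjugacy classes of finitely generated maximal subgroups of infinite index. Moreover, for $n\ge 2$, every large cocompact arithmetic lattice in $\PU(n,1)$ has a finite index subgroup with this property.
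\end{theorem}

We know of no earlier example in the literature of a finitely generated maximal subgroup of infinite index in a lattice of $\PU(2,1)$. Such a subgroup is profinitely dense, so these lattices are not subgroup separable; compare Sun's work \cite{Sun} on real hyperbolic lattices.

The technical heart of the paper is Proposition \ref{prop-main}, a finite generation theorem for the equalizer of two homomorphisms to $F$. It has two antecedents. The first is Mihailova's use of fiber products in $F\times F$ \cite{Mi}, where the two factors commute. The second is the theorem of Friedl--Vidussi \cite{FV} and Kropholler--Walsh \cite{KW} that a homomorphism to $\Z$ mixing the base and fiber directions of an extension can be chosen with finitely generated kernel. The use of fibrations to find exotic finitely generated subgroups of complex hyperbolic lattices is due to Kapovich \cite{Kap}. We give Scholium \ref{schol} a precise form in three settings:
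\begin{enumerate}
\item abstract exact sequences (Theorem \ref{thm-general}),
\item complex hyperbolic lattices (Theorems \ref{thm-dm} and \ref{thm-arith}), and
\item cubulated hyperbolic extensions (Theorem \ref{thm-hyp}).
\end{enumerate}

The geometry behind all three is the same. The equalizer meets the fiber group in an infinitely generated subgroup $L$, and the Schreier graph of $L$ is a tree of finite graphs. Elements of the equalizer act on this graph as translations of the tree, up to an error caused by the monodromy. After passing to a suitable cover of the fiber, the error is smaller than the translation length. A finite piece of the graph then generates all the rest.

\section{A fact about fiber products}

In this section we prove Proposition \ref{prop-main}. It allows us to transplant the following classical fact \cite{Mi} to groups with no commuting free subgroups.

\begin{fact}\label{fact}
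{\rm For a normal subgroup $N$ of $F$, let
$$P_N=\{(f,f')\in F\times F: fN=f'N\}.$$
The subgroups of $F\times F$ containing the diagonal are exactly the groups $P_N$, and $P_N$ has index $|F/N|$. If $N$ is the normal closure of $r_1,\dots,r_k$, then $P_N$ is generated by the diagonal and the elements $(1,r_j)$.}
\end{fact}

Indeed, suppose $P$ contains the diagonal and put $N=\{f:(1,f)\in P\}$. Conjugating by diagonal elements shows that $N$ is normal. The identity $(f,f')=(f,f)(1,f^{-1}f')$ shows that $P=P_N$ and gives the other assertions. In particular, $P_N$ is maximal if and only if $F/N$ is simple.

\subsection{Preliminaries}

We write $|s|$ for the word length of $s\in F$. All edges of graphs have length one.

\begin{defn}\label{def-pair}
Let $G$ be a finitely generated group and $K$ a finitely generated normal subgroup. A \emph{transverse pair} for $(G,K)$ is a pair of homomorphisms $\psi,\theta:G\to F$ such that
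$$\psi(K)=1,\qquad \psi(G)=F,\qquad \theta(K)=F.$$
Its \emph{equalizer} is $\{g\in G:\psi(g)=\theta(g)\}$.
\end{defn}

For a transverse pair, $(\psi,\theta):G\to F\times F$ is onto, and the equalizer is the preimage of the diagonal.

\begin{defn}\label{def-large}
An exact sequence $(*)$ of finitely generated groups is \emph{transversely large} if
\begin{enumerate}
\item $Q$ is large, and
\item some finite index subgroup $G'<G$ admits a homomorphism $\vartheta$ onto a large group $\Lambda$ such that $\vartheta(K\cap G')$ has finite index in $\Lambda$.
\end{enumerate}
\end{defn}

Largeness and finite generation pass to finite index subgroups. Hence the sequence induced by $(*)$ on any finite index subgroup of $G$ is again transversely large.

\begin{lemma}\label{lem-virtual}
If $(*)$ is transversely large, there is a finite index subgroup $G_0<G$ such that $(G_0,K\cap G_0)$ has a transverse pair.
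\end{lemma}

\begin{proof}
Choose finite index subgroups of $Q$ and of $\Lambda$ that map onto $F$, and let $G''<G'$ be the intersection of their preimages. We obtain homomorphisms $\psi_0,\theta_0:G''\to F$. Put $K_0=K\cap G''$. It has finite index in $K$, so it is finitely generated. We have $\psi_0(K_0)=1$, and both $\psi_0(G'')$ and $\theta_0(K_0)$ have finite index in $F$.

Let $G_0=\theta_0^{-1}(\theta_0(K_0))$. This is a finite index subgroup of $G''$ with $K\cap G_0=K_0$. The groups $\psi_0(G_0)$ and $\theta_0(G_0)=\theta_0(K_0)$ are non-abelian free groups. Composing $\psi_0$ and $\theta_0$ with surjections of these groups onto $F$ gives a transverse pair.
\end{proof}

The next lemma supplies the covers that we need.

\begin{lemma}\label{lem-necks}
For every $M\ge1$ there is a finite quotient $P$ of $F$ whose Cayley graph $\Theta$, with respect to $x,y$, has two edges $e_1,e_2$ with the following properties.
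\begin{enumerate}
\item The graph $\Theta^\circ$ obtained by deleting the interiors of $e_1,e_2$ is connected.
\item The four endpoints of $e_1,e_2$ are pairwise at distance greater than $M$ in $\Theta^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda:F\to\Z/(2M+2)$ send $x$ to $0$ and $y$ to $1$. By residual finiteness, there is a finite quotient $P$ of $F$ through which $\lambda$ factors and in which every non-trivial element of length at most $M+1$ survives. Let $e_1$ and $e_2$ be the $x$-edges starting at $1$ and at $y^{M+1}$.

Each $e_i$ lies on a cycle of $x$-edges. These two cycles are disjoint, because $\lambda$ equals $0$ on one and $M+1$ on the other. Thus the ends of each $e_i$ are joined in $\Theta^\circ$, and (1) follows.

The values of $\lambda$ also show that an endpoint of $e_1$ is at distance at least $M+1$ from an endpoint of $e_2$. Finally, suppose that the ends of one $e_i$ were joined by a path of length at most $M$ in $\Theta^\circ$. A shortest such path, followed by $e_i$, would be a reduced closed path of length between $1$ and $M+1$. This contradicts the choice of $P$.
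\end{proof}

\subsection{Finitely generated equalizers from sparse covers}

\begin{prop}\label{prop-main}
Let $(\psi,\theta)$ be a transverse pair for $(G,K)$. Then there are a finite index subgroup $G_1<G$ and a homomorphism $\theta_1:G_1\to F$ such that $(\psi|_{G_1},\theta_1)$ is a transverse pair for $(G_1,K\cap G_1)$ with finitely generated equalizer.
\end{prop}

\begin{proof}
\emph{Step 1: the monodromy.}
Choose $\hat x,\hat y\in K$ with $\theta(\hat x)=x$ and $\theta(\hat y)=y$. Multiplying the members of a finite generating set of $K$ by suitable words in $\hat x,\hat y$, we obtain a generating set
$$\A=\{\hat x,\hat y,a_1,\dots,a_m\}$$
of $K$ with $\theta(a_i)=1$ for all $i$.

For each of the twelve elements $u\in F$ with $|u|=2$, choose $w_u\in G$ with $\psi(w_u)=u$. Since $\theta(K)=F$ and $\psi(K)=1$, we may multiply $w_u$ by an element of $K$ so that also $\theta(w_u)=1$. The automorphism $\alpha_u(k)=w_u^{-1}kw_u$ of $K$ then satisfies
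\begin{equation}\label{eq-inv}
\theta\circ\alpha_u=\theta|_K .
\end{equation}
Fix $M\ge1$ such that $\alpha_u(a)$ has $\A$-length at most $M$ for all $u$ and all $a\in\A$.

\smallskip
\emph{Step 2: the cover.}
Let $P,\Theta,e_1,e_2$ be given by Lemma \ref{lem-necks} for this $M$, and let $F_1=\ker(F\to P)=\pi_1(\Theta,1)$. Define $r:F_1\to F$ by following a loop in $\Theta$ and recording $x^{\pm1}$ at each crossing of $e_1$ and $y^{\pm1}$ at each crossing of $e_2$, the sign being the direction of the crossing. As $\Theta^\circ$ is connected, $r$ is onto. Put
$$G_1=\theta^{-1}(F_1),\qquad K_1=K\cap G_1,\qquad \theta_1=r\circ\theta|_{G_1}.$$
Then $G_1$ has finite index in $G$, and $K_1$ is finitely generated with $\theta_1(K_1)=F$. Since $\theta(K)=F$ we have $G=KG_1$, and so $\psi(G_1)=F$. Hence $(\psi|_{G_1},\theta_1)$ is a transverse pair. Note that $w_u\in G_1$ and $\theta_1(w_u)=1$.

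Let $E$ be the equalizer of this pair, and let
$$L=E\cap K_1=\ker(\theta_1|_{K_1}).$$
Observe that $L$ contains $K\cap\ker\theta$.

\smallskip
\emph{Step 3: the Schreier graph of $L$.}
Let $\Theta^+$ and $Y$ be the quotients of the Cayley graph of $(K,\A)$ by the left actions of $K_1$ and $L$. Edge paths in these graphs spell elements of $K$. The group $L$ consists of the elements spelled by closed paths in $Y$ at the base vertex.

The graph $\Theta^+$ is $\Theta$ with loops labelled $a_1,\dots,a_m$ attached at each vertex. The graph $Y$ is the regular cover of $\Theta^+$ with deck group $F$ defined by recording crossings of $e_1,e_2$. Thus $Y$ is a union of \emph{blocks} $Y_s$, $s\in F$, and \emph{necks}. Each block is a copy of the finite connected graph obtained from $\Theta^+$ by deleting the interiors of $e_1,e_2$. The necks are the lifts of $e_1$ and $e_2$; they join $Y_s$ to $Y_{sx}$ and to $Y_{sy}$. So the blocks are arranged as the vertices of the Cayley tree of $F$. By Lemma \ref{lem-necks}(2), the four points where necks are attached to a block are pairwise at distance greater than $M$ in that block. For $R\ge0$, let $Y(R)$ be the union of the blocks $Y_s$ with $|s|\le R$ and of the necks between them.

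Let $A<L$ be the finitely generated group of elements spelled by closed paths at the base vertex that stay in its block. Choose a based loop in $\Theta^+$ that crosses $e_1$ once, positively, and does not cross $e_2$. Let $\tilde x\in K_1$ be the element it spells, and define $\tilde y$ in the same way using $e_2$. This gives a homomorphism $s\mapsto\tilde s$ from $F$ to $K_1$ with $\theta_1(\tilde s)=s$. Put
$$A_s=\tilde sA\tilde s^{-1},\qquad L_R=\langle A_s:|s|\le R\rangle .$$
Each $L_R$ is finitely generated.

For a reduced word $s$, the corresponding concatenation of the chosen loops lifts to a path from the base vertex of $Y$ to its translate in $Y_s$. This path crosses each neck between these two blocks exactly once, and no other neck. Necks are separating edges. Adding one block at a time and applying van Kampen's theorem, we find:
\begin{equation}\label{eq-loops}
\text{$L_R$ is the set of elements spelled by based closed paths in $Y(R)$.}
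\end{equation}
In particular $L=\bigcup_RL_R$.

\smallskip
\emph{Step 4: the monodromy costs one layer of blocks.}
We claim that
\begin{equation}\label{eq-erode}
L_{R-1}\subset w_uL_Rw_u^{-1}\qquad\text{for all $R\ge1$ and $|u|=2$.}
\end{equation}
Let $k\in L_{R-1}$. By \eqref{eq-loops}, $k$ is spelled by a closed path in $Y(R-1)$, with labels $b_1,\dots,b_\ell\in\A^{\pm1}$. Its vertices are the cosets $Lk_j$, where $k_j=b_1\cdots b_j$. Replace each $b_j$ by a word of length at most $M$ representing $\alpha_u(b_j)$. The resulting path $\gamma$ from the base vertex spells $\alpha_u(k)$. It is a concatenation of paths of length at most $M$ joining the consecutive vertices $L\alpha_u(k_j)$.

By \eqref{eq-inv}, $\alpha_u(k_j)k_j^{-1}\in K\cap\ker\theta\subset L$. Hence $L\alpha_u(k_j)=Lk_j$. So $\gamma$ is closed, and each of its pieces starts in $Y(R-1)$. A path that starts in $Y(R-1)$ and leaves $Y(R)$ must run through some block $Y_s$, $|s|=R$, from one neck to a different one. It therefore has length greater than $M$. Thus $\gamma$ lies in $Y(R)$, and $w_u^{-1}kw_u=\alpha_u(k)\in L_R$ by \eqref{eq-loops}. This proves \eqref{eq-erode}.

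\smallskip
\emph{Step 5: translation gains two layers.}
For $|u|=2$ put $h_u=\tilde u\,w_u$. Then $\psi(h_u)=u=\theta_1(h_u)$, so $h_u\in E$. Let $E_0<E$ be the finitely generated group generated by $L_1$ and the twelve elements $h_u$.

We show by induction that $L_R\subset E_0$ for all $R\ge1$. Assume this for $R$, and let $|s|=R+1$. Write $s=us'$ with $|u|=2$ and $|s'|=R-1$. By \eqref{eq-erode},
$$A_s=\tilde uA_{s'}\tilde u^{-1}\subset \tilde u\,w_uL_Rw_u^{-1}\tilde u^{-1}=h_uL_Rh_u^{-1}\subset E_0 .$$
Hence $L_{R+1}\subset E_0$. It follows that $L\subset E_0$.

Finally, since $\theta_1(K_1)=F$ and $\psi(K_1)=1$, every coset of $K_1$ in $G_1$ meets $E$. So $E/L\cong G_1/K_1$ is finitely generated. The group $E$ is generated by $E_0$ together with lifts of finitely many generators of $E/L$.
\end{proof}

\section{Fibrations of ball quotients}

We now collect the geometric input, and use it to produce transversely large sequences. Let $\BB^n$ denote the unit ball in $\mathbb C^n$, on which $\PU(n,1)$ acts by biholomorphisms.

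\subsection{Deligne--Mostow lattices}

Let $\MM_{0,k}$ be the moduli space of $k$ distinct ordered points on the Riemann sphere. Its fundamental group is the pure mapping class group of the sphere with $k$ marked points. The compactification $\overline{\MM}_{0,5}$ adds ten curves $D_{ij}$, along which the points $i$ and $j$ collide. A meridian of $D_{ij}$ represents the Dehn twist $\tau_{ij}$ about a curve enclosing just these two points. The twist $\tau_{ij}$ is well defined up to conjugacy.

Let $\mu=(\mu_1,\dots,\mu_5)$ be positive rational numbers with sum $2$. Assume that for all $i\ne j$,
\begin{equation}\label{eq-int}
\mu_i+\mu_j<1\qquad\text{and}\qquad n_{ij}:=(1-\mu_i-\mu_j)^{-1}\in\Z .
\end{equation}

\begin{theorem}[{\cite[\S\S10--12]{DM}; see also \cite{Th}}]\label{thm-DM}
Under \eqref{eq-int} there is a cocompact lattice $\Gamma_\mu<\PU(2,1)$ with $\Gamma_\mu\backslash\BB^2=\overline{\MM}_{0,5}$. The quotient map is an unramified covering with deck group $\Gamma_\mu$ over $\MM_{0,5}$, and is ramified to order $n_{ij}$ over $D_{ij}$.

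Let $d$ be the least common denominator of the $\mu_i$. Then $\Gamma_\mu$ is arithmetic if and only if, for every integer $c$ prime to $d$ with $1<c<d-1$, the fractional parts of the five numbers $c\mu_i$ have sum $1$ or $4$.
\end{theorem}

The ball is simply connected. So the fundamental group of the preimage of $\MM_{0,5}$ is normally generated by meridians of the ramification curves, and we obtain the standard presentation
\begin{equation}\label{eq-pres}
\Gamma_\mu=\pi_1(\MM_{0,5})\big/\langle\!\langle\tau_{ij}^{\,n_{ij}}\rangle\!\rangle .
\end{equation}

For $k\in\{1,\dots,5\}$, let $\Delta_k$ be the triangle group
$$\langle z_1,z_2,z_3\mid z_1^{p_1},\,z_2^{p_2},\,z_3^{p_3},\,z_1z_2z_3\rangle,$$
where $p_1,p_2,p_3$ are the numbers $\gcd(n_{ab},n_{cd})$ for the three ways of splitting $\{1,\dots,5\}\setminus\{k\}$ into pairs $\{a,b\},\{c,d\}$. We call $\Delta_k$ hyperbolic if $\sum1/p_i<1$. In that case it contains a closed surface group of genus at least two with finite index, so it is large. The forgetful maps in the next lemma were studied by Deraux \cite{De}.

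\begin{lemma}\label{lem-dm}
Forgetting the $k$-th point induces an exact sequence
$$1\to K_k\to\Gamma_\mu\to\Delta_k\to1$$
with $K_k$ finitely generated. If $\Delta_4$ and $\Delta_5$ are hyperbolic, then the sequence for $k=5$ is transversely large.
\end{lemma}

\begin{proof}
By the Birman exact sequence \cite[Chapter 4]{FM}, forgetting the $k$-th point maps $\pi_1(\MM_{0,5})$ onto $\pi_1(\MM_{0,4})$. The kernel is the group of pushes of the $k$-th point, which is free of rank three. Let $K_k$ be its image in $\Gamma_\mu$.

The space $\MM_{0,4}$ is a sphere with three punctures, one for each splitting into pairs $\{a,b\},\{c,d\}$. The twists $\tau_{ak}$ map to the identity. The twists $\tau_{ab}$ and $\tau_{cd}$ both map to loops around the corresponding puncture. By \eqref{eq-pres}, $\Gamma_\mu/K_k=\Delta_k$.

Now forget the fourth point. We may identify the resulting copy of $\MM_{0,4}$ with the set of positions of the fifth point in the complement of the first three. Every loop there can be perturbed to miss the fourth point. So the pushes of the fifth point map onto $\pi_1(\MM_{0,4})$, and $K_5$ maps onto $\Delta_4$. Thus Definition \ref{def-large} holds with $G'=\Gamma_\mu$ and $\Lambda=\Delta_4$.
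\end{proof}

\subsection{Holomorphic maps to curves}

\begin{lemma}\label{lem-two}
Let $X$ be a compact connected complex manifold. Let $f_i:X\to C_i$, $i=1,2$, be holomorphic maps to compact Riemann surfaces of genus at least two, whose differentials are linearly independent at some point. Then $\pi_1(X)$ is the middle term of a transversely large sequence.
\end{lemma}

\begin{proof}
By Stein factorization we may assume that $f_1$ has connected fibers. Its target still has genus at least two, and $f_1$ induces a surjection on fundamental groups. The differentials are independent on a non-empty open set, so $f_2$ is non-constant on some regular fiber $Z$ of $f_1$.

Let $K$ be the image of $\pi_1(Z)$ in $G=\pi_1(X)$. It is finitely generated. The union $X^\circ$ of the regular fibers is a fiber bundle, so the image of $\pi_1(Z)$ is normal in $\pi_1(X^\circ)$. The complement of $X^\circ$ is a proper analytic subset, so $\pi_1(X^\circ)\to G$ is onto. Hence $K$ is normal in $G$. The quotient $G/K$ maps onto $\pi_1(C_1)$ and is therefore large.

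The map $f_2|_Z$ factors as a surjection with connected fibers followed by a branched covering of $C_2$. So $(f_2)_*(K)$ has finite index in $\pi_1(C_2)$. We may take $G'=G$, $\vartheta=(f_2)_*$ and $\Lambda=(f_2)_*(G)$.
\end{proof}

We shall use the following form of the Castelnuovo--de Franchis theorem.

\begin{theorem}[{\cite{Cat}; see \cite[Chapter 2]{ABCKT}}]\label{thm-cat}
Let $X$ be a compact K\"ahler manifold. If $H^1(X;\mathbb R)$ contains two linearly independent classes with zero cup product, then $X$ maps holomorphically onto a compact Riemann surface of genus at least two.
\end{theorem}

For arithmetic lattices, one fibration produces a second.

\begin{prop}\label{prop-hecke}
Let $\Gamma<\PU(n,1)$, $n\ge2$, be a large cocompact arithmetic lattice. Then a finite index subgroup of $\Gamma$ is the middle term of a transversely large sequence.
\end{prop}

\begin{proof}
Passing to a finite index subgroup, we may assume that $\Gamma$ is torsion-free and maps onto $F$. Pulling back $H^1(F;\mathbb R)$ gives two independent classes with zero cup product. By Theorem \ref{thm-cat} there is a holomorphic surjection $f:\Gamma\backslash\BB^n\to C$, where $C$ has genus at least two. Lift it to a non-constant holomorphic function $\tilde f$ from $\BB^n$ to the unit disc.

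We claim that $d\tilde f\wedge d(\tilde f\circ g)\not\equiv0$ for some $g$ in the commensurator of $\Gamma$. The commensurator of an arithmetic lattice is dense in $\PU(n,1)$ \cite[Chapter IX]{Mar}. So if the claim fails, then by continuity the wedge product vanishes for all $g\in\PU(n,1)$. Choose $z$ with $d\tilde f_z\neq0$ and let $g$ range over the stabilizer $\mathrm U(n)$ of $z$. It follows that this stabilizer preserves the complex line spanned by $d\tilde f_z$ in the cotangent space. This is impossible for $n\ge2$, and the claim follows.

For such a $g$, both $\tilde f$ and $\tilde f\circ g$ descend to holomorphic maps from the compact manifold $(\Gamma\cap g^{-1}\Gamma g)\backslash\BB^n$ to $C$. Lemma \ref{lem-two} applies.
\end{proof}

\section{Maximal subgroups come from fiber products}

We can now prove the main theorems. We treat abstract exact sequences first, and then the two families of examples from the Introduction.

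\subsection{Transversely large sequences}

Recall that Thompson's group $V$ is infinite, simple and finitely presented, and contains every finite group \cite{CFP}. Donoven and Harper \cite{DH} proved that every non-trivial element of $V$ belongs to a generating pair.

\begin{theorem}\label{thm-general}
Let $(*)$ be transversely large. Then there are a finite index subgroup $G_1<G$ and a surjection $\eta:G_1\to F\times F$ such that $E_N=\eta^{-1}(P_N)$ is finitely generated whenever $F/N$ is finitely presented. We may choose $G_1$ inside any given finite index subgroup of $G$. Further:
\begin{enumerate}
\item $G_1$ has infinitely many conjugacy classes of finitely generated maximal subgroups of infinite index.
\item $G$ is not subgroup separable.
\item $G$ has a finitely generated subgroup with unsolvable membership problem.
\end{enumerate}
\end{theorem}

\begin{proof}
We may first replace $G$ by the given finite index subgroup. Lemma \ref{lem-virtual} and Proposition \ref{prop-main} then give a finite index subgroup $G_1$ and a transverse pair $(\psi,\theta_1)$ on $G_1$ whose equalizer $E$ is finitely generated. Let $\eta=(\psi,\theta_1)$.

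The group $E$ contains $\ker\eta$ and maps onto the diagonal. If $F/N$ is finitely presented, then $N$ is the normal closure of finitely many elements $r_j$. By Fact \ref{fact}, $E_N$ is generated by $E$ and one preimage of each $(1,r_j)$. So it is finitely generated.

For (1), given $k\ge2$, choose a generating pair of $V$ whose first element has order $k$. Let $N_k$ be the kernel of the corresponding surjection $F\to V$. The groups $N_k$ are distinct, since $x$ has order $k$ in $F/N_k$. By Fact \ref{fact}, the finitely generated group $E_{N_k}$ is maximal and of infinite index in $G_1$. The diagonal of $V\times V$ contains no non-trivial normal subgroup of $V\times V$, as $V$ has trivial center. So the normal core of $E_{N_k}$ in $G_1$ is $\eta^{-1}(N_k\times N_k)$. These cores are distinct, and hence the groups $E_{N_k}$ are pairwise non-conjugate.

For (2), a finite index subgroup of $G$ containing $E_{N_2}$ meets $G_1$ in a subgroup strictly larger than $E_{N_2}$. It therefore contains $G_1$. So $E_{N_2}$ is not an intersection of finite index subgroups of $G$.

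For (3), choose $N$ such that $F/N$ is finitely presented and has unsolvable word problem \cite[Chapter IV]{LS}. Choose a homomorphism $s\mapsto\tilde s$ from $F$ to $G_1$ with $\eta(\tilde s)=(1,s)$. Then $\tilde s\in E_N$ if and only if $s\in N$.
\end{proof}

\subsection{Complex hyperbolic lattices}

\begin{theorem}\label{thm-dm}
Let $\mu$ be one of
$$\tfrac15(2,2,2,2,2),\qquad\tfrac1{15}(4,8,6,6,6).$$
Then the cocompact lattice $\Gamma_\mu<\PU(2,1)$ has a torsion-free finite index subgroup containing infinitely many conjugacy classes of finitely generated maximal subgroups of infinite index. The first of these lattices is arithmetic and the second is not.
\end{theorem}

\begin{proof}
In the first case all $n_{ij}$ equal $5$, so $\Delta_4$ and $\Delta_5$ are $(5,5,5)$ triangle groups. For $c=2,3$ the sums in Theorem \ref{thm-DM} are $4$ and $1$. Hence $\Gamma_\mu$ is arithmetic.

In the second case, for distinct $j,l\in\{3,4,5\}$, we have
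$$n_{12}=5,\qquad n_{1j}=3,\qquad n_{2j}=15,\qquad n_{jl}=5 .$$
So \eqref{eq-int} holds, and $\Delta_4$ and $\Delta_5$ are $(3,3,5)$ triangle groups. For $c=2$ the sum in Theorem \ref{thm-DM} is $(8+1+12+12+12)/15=3$. Hence $\Gamma_\mu$ is not arithmetic.

All these triangle groups are hyperbolic, so Lemma \ref{lem-dm} gives a transversely large sequence in both cases. By Selberg's lemma, $\Gamma_\mu$ has a torsion-free subgroup of finite index. Apply Theorem \ref{thm-general}, choosing $G_1$ inside it.
\end{proof}

\begin{theorem}\label{thm-arith}
Let $\Gamma<\PU(n,1)$, $n\ge2$, be a large cocompact arithmetic lattice. Then the conclusions of Theorem \ref{thm-general} hold for $G=\Gamma$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm-general} to the finite index subgroup given by Proposition \ref{prop-hecke}. Its conclusions pass to $\Gamma$.
\end{proof}

This completes the proof of Theorem \ref{thm-intro}. By Lemma \ref{lem-two}, Theorem \ref{thm-general} also applies to the fundamental group of any compact complex manifold with two independent maps to curves of genus at least two. Double Kodaira fibrations are examples.

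\subsection{Hyperbolic extensions}

A hyperbolic group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. By the work of Agol \cite{Ag} and Haglund--Wise \cite{HW}, such a group has a torsion-free finite index subgroup in which every quasiconvex subgroup is a retract of a further finite index subgroup. For these groups the second condition of Definition \ref{def-large} is automatic.

\begin{theorem}\label{thm-hyp}
In $(*)$, suppose that $G$ is a cubulated hyperbolic group, $K$ is infinite and finitely generated, and $Q$ is large. Then the conclusions of Theorem \ref{thm-general} hold.
\end{theorem}

\begin{proof}
We may replace $G$ by the finite index subgroup just described. Since $G$ is non-elementary and $K$ is infinite and normal, $K$ contains two independent loxodromic elements. High powers of these generate a quasiconvex free subgroup $\Lambda<K$ of rank two. Let $\vartheta:G'\to\Lambda$ be a retraction from a finite index subgroup. Then $\vartheta(K\cap G')=\Lambda$, so $(*)$ is transversely large.
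\end{proof}

The cubulated surface-by-free groups of Manning, Mj and Sageev \cite{MMS} provide examples, whenever the free quotient is non-abelian.

\smallskip
\noindent{\bf Two counter-examples:} The hypotheses on $Q$ and $K$ are both needed. First let $G$ be the fundamental group of a closed hyperbolic $3$-manifold fibering over the circle, with fiber group $K$. All hypotheses of Theorem \ref{thm-hyp} hold, except that $Q=\Z$ is not large. By \cite{GSS}, no finite index subgroup of $G$ has a finitely generated maximal subgroup of infinite index.

Next let $G$ be a free group of rank four, let $(\psi,\theta)$ be a surjection onto $F\times F$, and let $K=\ker\psi$. All conditions of Definition \ref{def-pair} hold, except that $K$ is not finitely generated. Free groups are subgroup separable \cite{Hall}, so the conclusions of Theorem \ref{thm-general} fail again.

\smallskip
Our construction requires passing to a finite index subgroup, and the maximal subgroups it produces have non-trivial normal core. We do not know whether these features can be avoided.

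\begin{prob}
Let $\Gamma$ be one of the two lattices $\Gamma_\mu$ of Theorem \ref{thm-dm}.
\begin{enumerate}
\item Does $\Gamma$ itself have a finitely generated maximal subgroup of infinite index?
\item Does some finite index subgroup of $\Gamma$ have a faithful primitive action with finitely generated point stabilizers?
\end{enumerate}
\end{prob}

\end{document}
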